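\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\sC}{\mathsf C}
\newcommand{\loc}{\rho_{\mathrm{loc}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{The isospectral problem for quadrilaterals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quadrilateral, convex or not, is determined among quadrilaterals by its Dirichlet spectrum, and also by its Neumann spectrum. We also prove that the Dirichlet spectrum determines every triangle and every trapezoid among all bounded convex domains. This extends a theorem of Hezari, Lu, and Rowlett, which compares two non-obtuse trapezoids.
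\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, and let $\Delta_\Omega=-\pa_1^2-\pa_2^2$ with the Dirichlet or the Neumann boundary condition. Kac \cite{kac} asked whether the eigenvalues of $\Delta_\Omega$ determine $\Omega$ up to congruence. Gordon, Webb, and Wolpert \cite{gww} found non-convex polygons for which they do not. For convex domains the question is open.

Positive answers are of two kinds. The first singles out one domain in a large class. This has been done for disks \cite{kac}, for ellipses of small eccentricity among smooth domains \cite{hz}, and for semi-regular polygons among convex piecewise smooth domains \cite{eg}. The second shows that the members of a restricted class have distinct spectra, as Zelditch \cite{zel} did for generic analytic domains with a reflection symmetry.

For polygons, results of the second kind begin with Durso's theorem \cite{durso} on triangles, which Grieser and Maronna \cite{gm} later derived from the heat trace alone. Lu and Rowlett \cite{lr} treated parallelograms. Hezari, Lu, and Rowlett combined the heat and wave traces to treat trapezoids with non-obtuse base angles, first for the Neumann condition \cite{hlrn} and then for the Dirichlet condition \cite{hlrd}. To our knowledge these remain the best results for quadrilaterals; see the recent account in \cite[\S1.2]{ell}.

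We solve the problem for all quadrilaterals.

\begin{theorem}\label{th:main}
Let $P$ and $Q$ be polygons with at most four sides, convex or not. If they have the same Dirichlet spectrum, or the same Neumann spectrum, then they are congruent.
\end{theorem}

We also obtain a result of the first kind. Call a convex quadrilateral $OXVY$ \emph{exceptional} if it has no parallel sides, the diagonal $OV$ bisects the angle at $O$, and the angles at $X$ and $Y$ are acute. These form a family of codimension one that contains no trapezoid.

\begin{theorem}\label{th:convex}
Let $Q$ be a triangle, a trapezoid, or any other convex quadrilateral that is not exceptional.
\begin{enumerate}
\item Every bounded convex domain with the Dirichlet spectrum of $Q$ is congruent to $Q$.
\item Every convex polygon with the Neumann spectrum of $Q$ is congruent to $Q$.
\end{enumerate}
\end{theorem}

The proofs in \cite{hlrn,hlrd} use the leading singularities of the wave trace at several closed geodesics; such singularities are computed in \cite{hil,fw}. We use the first exponentially small term in the heat trace instead, and compute its Laplace transform to all orders. This includes the Dirichlet contribution of an orbit running along a side, which was left uncomputed in \cite{hlrn,hlrd}. Together with the heat invariants, this term determines the length of one side and the angles at its ends. At most two quadrilaterals then remain, and a positivity argument separates them.

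Several of our tools come from work on the Casimir effect. These are alternating sums of heat traces \cite{schaden}, the scattering expansion for two obstacles and its sign \cite{kk}, and the Kontorovich--Lebedev description of scattering by a wedge \cite{mag}. Rigorous trace formulas for compact obstacles are proved in \cite{hsw,fs,hs}. We prove the versions we need.

\subsection{Organization of the paper}
Section \ref{s:heat} collects what we need from the heat trace. In Section \ref{s:prop} we use finite propagation speed to estimate the interaction between different parts of the boundary. Section \ref{s:geo} describes the relevant closed geodesics and computes their contributions. Both theorems are proved in Section \ref{s:proof}.

\section{Heat trace invariants of polygons}\label{s:heat}

A \emph{polygon} is a domain bounded by a simple closed polygonal curve with no angle equal to $\pi$. A \emph{dart} is a non-convex quadrilateral. A \emph{trapezoid} is a convex quadrilateral with two parallel sides, with no condition on its angles. We fix the boundary condition, and put $\eps=-1$ for Dirichlet and $\eps=1$ for Neumann.

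\subsection{The heat trace}
Let $P$ be a polygon with area $A$, perimeter $L$, and angles $\theta_j$. Put $q=\sum_j(1/\theta_j-1/\pi)$. As $t\downarrow0$,
\begin{equation}\label{heat}
\Tr e^{-t\Delta_P}=\frac{A}{4\pi t}+\frac{\eps L}{8\sqrt{\pi t}}+\frac{\pi q+2}{24}+r_P(t),\qquad r_P(t)=O(e^{-c/t}),
\end{equation}
for some $c>0$. The Dirichlet case is in \cite{vdb}. The Neumann case follows from it and \cite{kok} by doubling, as noted in \cite{hlrn}; see also \cite{mar}. Thus $A$, $L$, $q$, and the function
\[
\Xi_P(k)=\int_0^\infty e^{-k^2t}\,r_P(t)\,\frac{dt}{t}
\]
are spectral invariants. We use two more known facts. A triangle is determined among triangles by $A$, $L$, and $q$ \cite{gm}. Every convex polygon satisfies Lhuilier's inequality \cite[Ch.~I]{ft},
\begin{equation}\label{lhu}
L^2\ge4A\,\Gamma,\qquad \Gamma=\sum_j\cot(\theta_j/2),
\end{equation}
with equality for triangles.

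The case $\nu=0$ of the next lemma is the step by which the height and the heat invariants give the angles of a trapezoid, as in \cite{lr}.

\begin{lemma}\label{le:g}
For $0\le\nu<2$, $0<\beta\le\pi/2$, and $\nu(\pi-\beta)<\pi$, let
\[
g_\nu(\beta)=\frac{\nu^2}{\sin\nu\beta\,\sin\nu(\pi-\beta)},\qquad g_0(\beta)=\frac1{\beta(\pi-\beta)}.
\]
Then $g_\nu$ is strictly decreasing. If $\nu\ne\frac12$, the sums $\csc\beta_1+\csc\beta_2$ and $g_\nu(\beta_1)+g_\nu(\beta_2)$ determine the unordered pair $\beta_1,\beta_2$.
\end{lemma}

\begin{proof}
Let $a=\pi-2\beta>0$. Then $-g_\nu'=\nu^3\sin\nu a/(\sin^2\nu\beta\,\sin^2\nu(a+\beta))>0$, and
\[
g_\nu''/g_\nu'=-2\nu\big(\cot\nu a+\cot\nu\beta-\cot\nu(a+\beta)\big),
\]
with limiting values at $\nu=0$. We have $\nu\cot\nu x=1/x-\sum_{n\ge1}c_n\nu^{2n}x^{2n-1}$ with $c_n>0$. So $g_\nu''/g_\nu'$ is strictly decreasing in $\nu$. Since $g_{1/2}=\frac12\csc\beta$, it follows that $g_\nu$ is a strictly convex function of $\csc\beta$ for $\nu>\frac12$, and a strictly concave one for $\nu<\frac12$.
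\end{proof}

\begin{lemma}\label{le:angles}
Let $Q$ be a convex quadrilateral with angles $\theta_1,\theta_2,\alpha,\beta$, where $\alpha\le\beta$. Let $P$ be a convex polygon with the same $q$ that has two vertices with angles $\theta_1,\theta_2$. Then either $P$ is a quadrilateral with the same angles as $Q$, or $P$ has an angle smaller than $\alpha$ and $\Gamma(P)>\Gamma(Q)$.
\end{lemma}

\begin{proof}
Discard $\theta_1,\theta_2$ from both lists. Let $n(s)$ be the number of remaining angles of $P$ that are at most $s$, minus the same number for $Q$. If $f(\pi)=0$, the sums of $f$ over the angles of $P$ and of $Q$ differ by $-\int_0^\pi nf'$. Taking $f=\pi-s$ and $f=1/s-1/\pi$ shows that $n$ is orthogonal to $1$ and $s^{-2}$.

Suppose $n\not\equiv0$. Then $n$ changes sign at least twice. We have $n\ge0$ on $(0,\alpha)$. If $n(s)>0$ for some $s\ge\alpha$, then $P$ has two remaining angles that are at most $s$, so $n\ge0$ from there on. Hence $n$ is positive somewhere in $(0,\alpha)$, and there are $s_1<s_2$ with $n\le0$ between them and $n\ge0$ elsewhere.

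The Laurent series of $\csc^2(s/2)$ has positive coefficients, so this is a strictly convex function of $s^{-2}$. Subtracting the combination of $1$ and $s^{-2}$ that agrees with it at $s_1$ and $s_2$, we get $\Gamma(P)-\Gamma(Q)=\frac12\int_0^\pi n\csc^2(s/2)\,ds>0$.
\end{proof}

\subsection{Polygons among convex domains}

\begin{prop}\label{p:poly}
A bounded convex domain $\Omega$ with the Dirichlet spectrum of a polygon is a polygon.
\end{prop}

\begin{proof}
Let $r$ be the inradius of $\Omega$. For a compact convex set $\cK$, put $\|\cK\|=\max_{x\in\cK}|x|$, and let $V(\cK)$ be the area of $\Omega\ominus\cK=\{x:x+\cK\subset\Omega\}$. This is continuous in the Hausdorff metric.

We claim that on $0<s<r/\|\cK\|$ the third derivative of $V(s\cK)$ is a nonnegative measure. If $\Omega$ is a polygon, $V(s\cK)$ is $C^1$ and piecewise quadratic. Its second derivative is twice the area of the polygon circumscribed about $\cK$ with the same outer normals as $\Omega\ominus s\cK$. As $s$ grows, normals can only disappear, so this area is nondecreasing. The general case follows by taking polygons that decrease to $\Omega$. In particular,
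\[
\mathcal D(\cK):=V(3\cK)-3V(2\cK)+3V(\cK)-|\Omega|\ge0\qquad\text{if }3\|\cK\|<r.
\]

Let $\cK_0$ be the convex hull of the Brownian bridge from $0$ to $0$ in time $1$ with generator $-\Delta$. The Feynman--Kac formula gives $4\pi s^2\Tr e^{-s^2\Delta_\Omega}=\mathbb E\,V(s\cK_0)$. By \eqref{heat}, $\mathbb E\,\mathcal D(s\cK_0)=O(e^{-c/s^2})$. The function $\mathcal D$ is bounded, and $3s\|\cK_0\|\ge r$ has probability $O(e^{-c/s^2})$. So the positive part of $\mathcal D(s\cK_0)$ also has expectation $O(e^{-c/s^2})$, for some $c>0$.

By Schilder's theorem, $s\cK_0$ lies in a given neighborhood of the segment $[0,v]$ with probability at least $e^{-(|v|^2+o(1))/s^2}$. Hence $\mathcal D([0,v])=0$ for all small $v$. So there is $\eta\in(0,r)$ such that, for every unit vector $u$, the function
\[
V([0,su])=\int(\ell(y)-s)_+\,dy
\]
is quadratic on $0<s<\eta$. Here $\ell(y)$ is the length of the chord parallel to $u$ with transverse coordinate $y$.

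The interval $\{\ell\ge s\}=[y_-(s),y_+(s)]$ therefore has length affine in $s$. Since $y_+$ and $-y_-$ are concave, both are affine. Suppose a supporting line parallel to $u$ touches $\pa\Omega$ at just one point $p$. Starting there, $\ell$ grows affinely from $0$ to $\eta$. As $\ell$ is a sum of two concave functions, one for each boundary arc issuing from $p$, both arcs are straight over this range. Thus $p$ is an endpoint of a maximal boundary segment of length at least $\eta/2$. So $\overline\Omega$ has finitely many exposed points, and it is their convex hull by Straszewicz's theorem.
\end{proof}

\section{Finite propagation speed and the remainder in the heat trace}\label{s:prop}

In this section $\Omega$ may be any finite disjoint union of Lipschitz domains, bounded or not, whose boundaries consist of finitely many segments, rays, and lines. We extend functions of $\Delta_\Omega$ by zero to $L^2(\R^2)$. For $k\ge1$ and $\lambda=k^2$, let
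\[
G_\Omega=(\Delta_\Omega+\lambda)^{-1},\qquad\rho_\Omega(x)=G_\Omega^2(x,x).
\]
The Sobolev inequality shows that $\rho_\Omega$ is bounded. For a polygon, $\int\rho_P=\Tr G_P^2$ is a spectral invariant, and it differs from $\pa_\lambda^2\Xi_P$ by a linear combination of $k^{-2},k^{-3},k^{-4}$. If $\Theta(x,k)$ is a function whose integral in $x$ decays exponentially in $k$, we write $[\Theta](k)$ for the solution of $\pa_\lambda^2[\Theta]=\int\Theta\,dx$ that tends to zero.

\begin{defn}
Let $F_1,\dots,F_m$ be closed sets. A family $\Omega_I$, indexed by $I\subset\{1,\dots,m\}$, is \emph{adapted} to them if $\Omega_{I\cup\{i\}}\setminus F_i=\Omega_I\setminus F_i$ for all $I$ and $i$. Its \emph{density} is $\Theta=\sum_I(-1)^{|I|}\rho_{\Omega_I}$. It is \emph{confined} if every closed curve $\gamma$ meeting all the $F_i$ lies in the disk $|x|\le C(1+|\gamma|)$, where $|\gamma|$ is its length. In that case there is a shortest such curve, and we call its length the \emph{period}.
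\end{defn}

We abbreviate $G_I=G_{\Omega_I}$ and $\Delta_I=\Delta_{\Omega_I}$. Let $\Lambda(B,B')$ be the infimum of the lengths of plane paths from $B'$ to $B$ that meet every $F_i$.

\begin{lemma}\label{le:fps}
For an adapted family and every $\eta>0$,
\[
\Big\|1_B\sum_I(-1)^{|I|}G_I1_{B'}\Big\|\le Ce^{-k\Lambda(B,B')},\qquad|\Theta(x)|\le C_\eta(1+\Lambda(x,x))\,e^{-k(\Lambda(x,x)-\eta)}.
\]
The first bound also holds for complex $k$ with $\operatorname{Re}k\geq1$, with $\operatorname{Re}k$ in the exponent. If the family is confined with period $\Lambda>0$, then $\int|\Theta|\,dx$ and $[\Theta]$ are $O(e^{-(\Lambda-\eta)k})$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{cos}
1_B\sum_I(-1)^{|I|}\cos(t\sqrt{\Delta_I})\,1_{B'}=0\qquad\text{for }0<t<\Lambda(B,B').
\end{equation}
Let $n$ be odd, $\tau=t/n$, and $c_I=\cos(\tau\sqrt{\Delta_I})$. By finite propagation speed, $c_I$ enlarges supports by at most $\tau$, and $c_Iu=c_{I\cup\{i\}}u$ if the support of $u$ is farther than $\tau$ from $F_i$. The operator $\cos(t\sqrt{\Delta_I})$ is the $n$th Chebyshev polynomial in $c_I$, a combination of $c_I,\dots,c_I^n$.

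Tile the plane by squares of diameter $\tau/n$. Expand $1_Bc_I^p1_{B'}$ into terms $1_{B\cap B_p}c_I1_{B_{p-1}}\cdots c_I1_{B_0\cap B'}$, where the $B_j$ are squares. Such a term vanishes unless consecutive squares are within $\tau$ of each other. If in addition every $F_i$ is within $\tau$ of one of the squares, then $\Lambda(B,B')\le t+(4m+2)\tau$, which is false for large $n$. So some $F_i$ is farther than $\tau$ from all these squares, and the terms for $I$ and $I\cup\{i\}$ cancel. This proves \eqref{cos}.

Now use
\[
\frac1{\mu^2+k^2}=\frac1k\int_0^\infty e^{-kt}\cos t\mu\,dt,\qquad\frac1{(\mu^2+k^2)^2}=\int_0^\infty\frac{1+kt}{2k^3}e^{-kt}\cos t\mu\,dt.
\]
The first formula gives the first bound. The second bound is trivial if $\Lambda(x,x)\le\eta$. Otherwise, by \eqref{cos}, we may insert in the second formula a smooth cutoff supported in $t\ge\Lambda(x,x)-\eta/2$. Integrating by parts four times bounds the resulting function of $\mu$ by $(1+\mu^2)^{-2}$ times the asserted quantity, and $(\Delta_I+1)^{-2}(x,x)$ is bounded. The last statement follows by integration.
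\end{proof}

Consider now a confined family with $m=2$ and $\delta=\dist(F_1,F_2)>0$. Write $G_0=G_\emptyset$ and $S_j=G_j-G_0$. A \emph{separating function} is a smooth function $\chi$ on $\overline{\Omega_\emptyset}$ with the following properties. It has bounded derivatives and zero normal derivative. It equals $1$ near $F_1$ and $0$ near $F_2$, and is extended by these values to the other $\Omega_I$. Finally, $N=\operatorname{supp}\nabla\chi$ contains no vertex, and $\dist(x,F_j)\ge\max(\frac25\delta,c|x|)$ on $N$. In our applications we obtain $\chi$ by mollifying the indicator of the set of points closer to $F_1$ than to $F_2$, after even reflection in the boundary.

\begin{prop}\label{p:two}
Let $\chi$ be a separating function and $\sC=[\Delta,\chi]$. Then
\[
[\Theta]=J+O(e^{-7\delta k/3}),\qquad J=-\Tr(\sC S_1\sC S_2).
\]
\end{prop}

\begin{proof}
The operator $\sC$ is skew-symmetric, of first order, and supported in $N$. Put $T_j=\sC S_j$. Near $N$, every function in the range of $S_j$ solves $(\Delta+\lambda)u=0$ with the boundary condition, and the boundary is straight. Cover $N$ by small disks. Reflection, interior regularity, and Lemma \ref{le:fps} give, for every $a<\frac25\delta$,
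\begin{equation}\label{Tj}
\|S_j1_N\|+\|T_j\|_1=O(e^{-ak}),\qquad\|T_j1_N\|_1=O(e^{-2ak}).
\end{equation}
Here $\|\cdot\|_1$ is the trace norm, and we used that $H^3\to L^2$ is of trace class on a disk. The same argument for complex $k$ shows that $T_j$ is holomorphic in trace norm.

Applying $\Delta+\lambda$ to $\chi G_{I'}$ and to $(1-\chi)G_{I'}$ gives
\begin{equation}\label{comm}
\chi G_{I'}-G_I\chi=G_I\sC G_{I'},\qquad(1-\chi)G_{I'}-G_I(1-\chi)=-G_I\sC G_{I'}.
\end{equation}
The first identity holds when $I,I'$ differ at most in the index $2$, and the second when they differ at most in the index $1$. Consequently
\[
G_0T_2=G_2T_2=\chi S_2,\qquad G_0T_1=G_1T_1=-(1-\chi)S_1,\qquad S_jT_j=T_j^2=0.
\]
Let $R=G_{12}-G_1-G_2+G_0$. Adding the instances $(I,I')=(12,1),(0,2)$ of the first identity in \eqref{comm} and $(12,2),(0,1)$ of the second gives $R=(R+S_1+S_2)(T_2-T_1)$. Hence, for large $k$,
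\[
R=(S_1T_2-S_2T_1)(1+T_1-T_2)^{-1}=S_1T_2-S_2T_1-S_1T_2T_1-S_2T_1T_2+R_1,
\]
where $\|R_1\|_1=O(e^{-6ak})$ by \eqref{Tj}.

Next, $\pa_\lambda T_1=-T_1G_1-\sC G_0S_1$. Also $G_1T_2=S_1T_2+\chi S_2$, and taking the adjoint of $G_0T_2=\chi S_2$ gives $T_2\sC G_0=-T_2\chi$. By cyclicity of the trace,
\[
\Tr\big((\pa_\lambda T_1)T_2\big)=\Tr\big((S_1T_2-S_2T_1)\chi-S_1T_2T_1\big).
\]
Symmetrically, $\Tr((\pa_\lambda T_2)T_1)=\Tr((S_1T_2-S_2T_1)(1-\chi)-S_2T_1T_2)$. Thus $\Tr R=-\pa_\lambda J+\Tr R_1$. Since $\int\Theta\,dx=-\pa_\lambda\Tr R$, integration in $\lambda$ completes the proof.
\end{proof}

\begin{prop}\label{p:chords}
Let two disjoint chords $F_1,F_2$ cut $\Omega$ into three pieces. Assume that the middle piece is a convex polygon, that the chords lie in different sides of it, and that they contain all its vertices. Let $\Theta$ be the density of the family $\Omega\setminus\bigcup_{i\in I}F_i$, and $\delta=\dist(F_1,F_2)$. Then $[\Theta]>0$ for large $k$, and
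\[
\lim_{k\to\infty}k^{-1}\log[\Theta]=-2\delta.
\]
If the chords have a common perpendicular through interior points of both, then $[\Theta]\ge ce^{-2\delta k}$ for large $k$.
\end{prop}

\begin{proof}
The upper bound is Lemma \ref{le:fps}. For the lower bound we apply Proposition \ref{p:two}, with $\chi$ constant on the two outer pieces.

Choose interior points $x_j\in F_j$ with $|x_1-x_2|$ close to $\delta$, and equal to $\delta$ in the last case. The segment $[x_1,x_2]$ lies in $\Omega$ and is transverse to both chords. Let $\phi_j\ge0$ be a smooth function on $F_j$, positive at $x_j$, with very small support. Let $\sigma_j$ be the single layer with density $\phi_j$ in the Dirichlet case, and the double layer in the Neumann case. Put $u_j=G_\Omega\sigma_j$ and $\mathcal E(u)=\|\nabla u\|^2+k^2\|u\|^2$.

The form domains for $\Omega$ and $\Omega\setminus F_j$ are nested. The function $u_j$ lies in the larger and is $\mathcal E$-orthogonal to the smaller. Therefore
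\[
\eps S_j\ge u_j\otimes u_j/\mathcal E(u_j).
\]
In the Dirichlet case $\mathcal E(u_j)=O(k^{-1})$ by the trace inequality. In the Neumann case $u_j$ minimizes $\mathcal E$ among functions with its jump across $F_j$. Comparison with a function supported within $1/k$ of $F_j$ gives $\mathcal E(u_j)=O(k)$. Since $G_\Omega\sC u_2=\chi u_2$, we obtain
\[
J=\Tr(S_1\sC S_2\sC^*)\ge\frac{\langle u_1,\sC u_2\rangle^2}{\mathcal E(u_1)\mathcal E(u_2)}=\frac{\langle\sigma_1,G_\Omega\sigma_2\rangle^2}{\mathcal E(u_1)\mathcal E(u_2)}.
\]

Apply Lemma \ref{le:fps} to the single closed set $\R^2\setminus\Omega$, and use interior regularity. This shows that near $(x_1,x_2)$ the kernel of $G_\Omega$ and its derivatives agree with those of $\frac1{2\pi}K_0(k|x-y|)$, up to errors exponentially smaller than $e^{-k|x-y|}$. The free kernel is comparable to $k^{-1/2}e^{-k|x-y|}$. By transversality, its mixed normal derivative has constant sign and is comparable to $k^{3/2}e^{-k|x-y|}$. For both boundary conditions, therefore,
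\[
J\ge ck\Big(\iint\phi_1(x)\phi_2(y)e^{-k|x-y|}\,dx\,dy\Big)^2.
\]
This gives the limit. In the last case the double integral is at least $ck^{-1/2}e^{-\delta k}$.
\end{proof}

\section{Closed geodesics inside a polygon and their contribution}\label{s:geo}

\subsection{Minimal sides}
Call a polygon \emph{admissible} if it is a dart, or is convex with at least four sides. Let $d$ be the least distance from a vertex to a side not containing it. Equivalently, $d$ is the least distance between disjoint sides. A segment of length $d$ from a vertex to such a side is a \emph{minimal segment}. Traversed back and forth, it is a closed geodesic in the sense of \cite{hlrd}. The orbit $2b$ and the boundary orbits of the $2h$ family in that paper are of this form.

For a side $e$ of length $\ell$, let $\theta_e\ge\beta_e$ be the angles at its ends, and put $\delta_e=\ell\sin\min(\beta_e,\pi/2)$.

\begin{lemma}\label{le:min}
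Let $P$ be admissible.
\begin{enumerate}
\item Each minimal segment is either a side $e$ with $\beta_e\ge\pi/2$, or the perpendicular from one end of a side $e$ to an interior point of the side adjacent to its other end. It meets only $e$ and its two neighbors. Moreover $\theta_e+\beta_e\ge\pi$ and $\delta_e=d$. We call $e$ a \emph{minimal side}.
\item If $\theta_e+\beta_e=\pi$ for some minimal side, then $P$ is a trapezoid of height $d$, and its parallel sides have a common perpendicular through interior points. We then say that $P$ is of \emph{band type}.
\item In a dart, the minimal sides contain the reflex vertex. A non-minimal side $e$ containing that vertex has $\delta_e>d$.
\item We have $d\le4A/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be convex, and let $[V,p]$ be a minimal segment from the vertex $V$ to the side $s$. Suppose $p$ is interior to $s$, so that $Vp\perp s$. A side at $V$ disjoint from $s$ makes an angle at least $\pi/2$ with $Vp$. So exactly one side $e$ at $V$ meets $s$. Its angle with $s$ is $\beta_e<\pi/2$, and $\theta_e\ge\pi-\beta_e$. Suppose instead that $p$ is a vertex. Each side at $p$ not containing $V$ makes an angle at least $\pi/2$ with $pV$, and the same holds with $p$ and $V$ exchanged. So $Vp$ is a side, and both its angles are at least $\pi/2$. This proves (1).

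In (2), the neighbors of $e$ are parallel at distance $d$, and their projections overlap in an interval. At the end of this interval away from $e$ there is another minimal segment. By (1), the ends of the two parallel sides away from $e$ are also joined by a side.

For (4), a largest inscribed disk touches two disjoint sides. Its radius $r$ therefore satisfies $d\le2r$, while $rL\le2A$.

Now let $P=OXVY$ be a dart with reflex vertex $V$. The line $YV$ meets $OX$, so the distance to $OX$ strictly increases from $V$ to $Y$. The same holds with $X$ and $Y$ exchanged. Hence every segment of length $d$ between opposite sides joins $V$ to $OX$ or $OY$. It does not end at $O$, because one of the angles $VOX$, $VOY$ is acute. This proves (1). The number $\delta_{XV}$ is the distance from $V$ to the ray $XO$, and a segment from $V$ to a point of this ray beyond $O$ crosses $OY$. This proves (3).

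For (4), we may assume that the angle at $Y$ is acute. Let $\beta$ be the angle at $X$. If $\beta\le\pi/2$, then (3) gives $2A\ge d(|OX|+|OY|)$. Also $L\le2(|OX|+|OY|)$, since $V$ lies in the triangle $OXY$. If $\beta>\pi/2$, then (3) gives $2A\ge d(|OX|\sin\beta+|OY|)$. Let the line $XV$ meet $OY$ at $Z$. Then $|XV|+|VY|\le|XZ|+|ZY|$ and $|XZ|\le|OZ|-|OX||\cos\beta|$. Hence $L\le|OX|(1-|\cos\beta|)+2|OY|\le|OX|\sin\beta+2|OY|$.
\end{proof}

\subsection{Contributions to the remainder}
Let $e$ be a side with $\pi<\theta_e+\beta_e<2\pi$. Let $H_e$ be the half-plane on the inner side of $e$, and let $W_1,W_2$ be the infinite wedges that agree with the polygon near the two ends of $e$. Let $U_e$ be the domain bounded by $e$ and the two rays extending its neighbors. Put
\[
\Theta^e=\rho_{U_e}-\rho_{W_1}-\rho_{W_2}+\rho_{H_e}.
\]
For $\pi/2<\theta<2\pi$, $\theta\neq\pi$, define
\[
D_\theta(u)=\frac{\nu\sin\pi\nu}{\cos\pi\nu-\cosh2\nu u},\qquad\nu=\frac\pi\theta.
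\]
These functions decay at distinct exponential rates, so together with the constant $1$ they are linearly independent. With $g_\nu$ as in Lemma \ref{le:g},
\begin{equation}\label{Dg}
D_\theta\big(i(\tfrac\pi2-\beta)\big)=-\frac{\sin\pi\nu}{2\nu}\,g_\nu(\beta).
\end{equation}

We say that $e$ is of \emph{altitude type} if $\beta_e\le\pi/2$, and of \emph{edge type} otherwise. In the first case put $\omega_e=1$ if $\beta_e<\pi/2$, and $\omega_e=\frac12$ if $\beta_e=\pi/2$.

\begin{prop}\label{p:side}
Write $\theta=\theta_e$ and $\beta=\beta_e$. For some $\eta>0$ we have $[\Theta^e]=J_e+O(e^{-(2\delta_e+\eta)k})$, where
\begin{align}
J_e&=\frac{\omega_e}{2\pi}\int_\R e^{-2k\delta_e\cosh v}\Big(D_\theta\big(i(\tfrac\pi2-\beta)\big)+\eps D_\theta(v)\Big)\,dv,\label{alt}\\
J_e&=\frac1{8\pi^2}\int_{\R^2}e^{-2k\delta_e\cosh u\cosh v}\big(D_\theta(u)+\eps D_\theta(v)\big)\big(D_\beta(u)+\eps D_\beta(v)\big)\,du\,dv,\label{edge}
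\end{align}
for altitude type and edge type, respectively.
\end{prop}

\begin{proof}
Let $e=[0,\ell]\times\{0\}$, with the angle $\theta$ at the origin and $H_e$ the upper half-plane. Let $F_j$ be the closed sector by which $W_j$ differs from $H_e$. These sectors have no common direction, and their distance is $\delta_e$, attained at the origin. So Proposition \ref{p:two} applies to $H_e,W_1,W_2,U_e$, and we must compute $J$.

Use polar coordinates $(r,\varphi)$ at either end of $e$, with $\varphi$ measured from $e$. Separation of variables by the Kontorovich--Lebedev transform \cite[\S10.43(v)]{dlmf} gives the Green function of the wedge of angle $\vartheta$ as
\[
\frac2{\pi^2}\int_0^\infty\mu\sinh(\pi\mu)K_{i\mu}(kr)K_{i\mu}(kr')\,\gamma^\vartheta_\mu(\varphi,\varphi')\,d\mu.
\]
Here $\gamma_\mu^\vartheta$ is the Green function of $-\pa_\varphi^2+\mu^2$ on $(0,\vartheta)$. Put $c_\mu(\varphi)=\frac12(e^{\mu\varphi}+\eps e^{-\mu\varphi})$. Then
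\[
\gamma_\mu^\vartheta-\gamma_\mu^\pi=\eps\mu^{-1}(\coth\mu\vartheta-\coth\mu\pi)\,c_\mu(\varphi)c_\mu(\varphi').
\]
Near $N\times N$, the kernel of $S_j$ is therefore
\[
\frac{2\eps}{\pi^2}\int_0^\infty m_\vartheta(\mu)\,u^j_\mu\otimes u_\mu^j\,d\mu,\qquad m_\vartheta(\mu)=\frac{\sinh\mu(\pi-\vartheta)}{\sinh\mu\vartheta},\qquad u^j_\mu=K_{i\mu}(kr)c_\mu(\varphi),
\]
with $\vartheta=\theta$ for $j=1$ and $\vartheta=\beta$ for $j=2$. On $N$ we have $r\ge c$ and $\varphi\le\min(\vartheta,\pi)-c$. Moreover $|K_{i\mu}(z)|\le e^{-w|\mu|}K_0(z\cos w)$ for $0\le w<\pi/2$. So the integrand and its first derivatives decay exponentially in $\mu$, $r$, and $r'$, and
\[
J=\frac4{\pi^4}\int_0^\infty\!\!\int_0^\infty m_\theta(\mu)m_\beta(\mu')\langle u^1_\mu,\sC u^2_{\mu'}\rangle^2\,d\mu\,d\mu'.
\]

By Green's formula, $\langle u^1_\mu,\sC u^2_{\mu'}\rangle$ is the integral of $u^1_\mu\pa_1u^2_{\mu'}-u^2_{\mu'}\pa_1u^1_\mu$ over the ray $x_1=\ell/2$, $x_2>0$. For $x_1>0$, a shift of contour gives
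\[
K_{i\mu}(kr)e^{-\mu\varphi}=\frac12\int_\R e^{-kx_1\cosh s+ikx_2\sinh s+i\mu s}\,ds.
\]
The same formula holds at the other end of $e$, with $\ell-x_1$ in place of $x_1$. Plancherel's theorem in $x_2$ now yields
\[
\langle u^1_\mu,\sC u^2_{\mu'}\rangle=\tfrac\pi2(K_-+\eps K_+),\qquad K_\pm=K_{i(\mu\pm\mu')}(z),\quad z=k\ell.
\]
Hence
\begin{equation}\label{J}
J=\frac1{4\pi^2}\int_{\R^2}m_\theta(\mu)m_\beta(\mu')(K_-+\eps K_+)^2=\frac1{2\pi^2}\int_{\R^2}m_\theta(\mu)m_\beta(\mu')(K_-^2+\eps K_-K_+).
\end{equation}

The product formula \cite[10.32.17]{dlmf} gives
\begin{equation}\label{prod}
K_-^2=\int_\R K_0(2z\cosh u)e^{2i(\mu-\mu')u}du,\qquad K_-K_+=\int_\R K_{2i\mu}(2z\cosh u)e^{2i\mu'u}du.
\end{equation}
Also $K_{2i\mu}(x)=\frac12\int_\R e^{-x\cosh v+2i\mu v}dv$. By residues, $\int_\R m_\theta(\mu)e^{2i\mu u}d\mu=D_\theta(u)$ for $|\operatorname{Im}u|<\min(\theta,\pi)-\pi/2$. If $\beta>\pi/2$, inserting these formulas in \eqref{J} and symmetrizing in $u,v$ gives \eqref{edge}.

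If $\beta\le\pi/2$, Fourier inversion and analytic continuation in \eqref{prod} give, for $|w|<\pi/2$,
\[
\int_\R e^{2w\mu'}K_-^2\,d\mu'=\pi e^{2w\mu}K_0(2z\cos w),\qquad\int_\R e^{2w\mu'}K_-K_+\,d\mu'=\pi K_{2i\mu}(2z\cos w).
\]
So, for $0\le w<\min(\theta,\pi)-\pi/2$, replacing $m_\beta(\mu')$ by $2\cosh2w\mu'$ turns \eqref{J} into
\[
\frac1{2\pi}\int_\R e^{-2z\cos w\cosh v}\big(D_\theta(iw)+\eps D_\theta(v)\big)\,dv.
\]
Since $m_{\pi/2}=1$, this proves \eqref{alt} for $\beta=\pi/2$. For $\beta<\pi/2$, take $w=\pi/2-\beta$ and write
\[
m_\beta(\mu')=2\cosh2w\mu'+\frac{\sinh\mu'(\pi-3\beta)}{\sinh\mu'\beta}.
\]
The first term gives \eqref{alt}. The second is bounded by $C\cosh2w'\mu'$ for some $w'\in[0,w)$. Since $m_\theta$ has constant sign, the first expression in \eqref{J} shows that it contributes $O(e^{-2z\cos w'})$.
\end{proof}

\begin{prop}\label{p:exp}
There is $\eta>0$, depending on $P$, such that the following hold as $k\to\infty$.
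\begin{enumerate}
\item If $P$ is a triangle, then $\Xi_P=O(e^{-(8A/L+\eta)k})$.
\item If $P$ is of band type, then $\Xi_P\ge ce^{-2dk}$ and $k^{-1}\log\Xi_P\to-2d$.
\item If $P$ is admissible and not of band type, then
\[
\Xi_P=\sum_{e\ \mathrm{minimal}}J_e+O(e^{-(2d+\eta)k}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The local terms.} Following the Brianchon--Gram identity, put
\[
\loc=\sum_W\rho_W-\sum_e\rho_{H_e}+\rho_{\R^2},
\]
summed over the wedges at the vertices and over the sides. We show below that $\int|\rho_P-\loc|$ is exponentially small. We claim that then $\Xi_P=[\rho_P-\loc]$.

In a half-plane, $k^2\rho=1/4\pi+\phi(k\dist(x,\pa H))$, where $\phi$ decays exponentially. For a wedge $W$, subtract $1_W/4\pi k^2$ from $\rho_W$. For each boundary ray, also subtract the corresponding $\phi$-term, restricted to the quadrant on the inner side of that ray. Far from the vertex, $W$ agrees on a disk of radius $c|x|$ about $x$ with a half-plane, the plane, or the empty set. By Lemma \ref{le:fps} the remainder is integrable, and by scaling its integral is a multiple of $k^{-4}$. For each side, the two quadrants minus the half-plane leave a half-strip, which contributes a multiple of $k^{-3}$. The indicator functions contribute a multiple of $k^{-2}$.

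Thus $\pa_\lambda^2\Xi_P-\int(\rho_P-\loc)$ is a combination of these three powers. It is exponentially small, so it vanishes. This proves the claim.

\emph{Convex polygons.} Let $s_i$, $i\in\mathbb Z/n$, be the sides, with lengths $\ell_i$ and outer normals $n_i$. Let $H_i=H_{s_i}$ and $F_i=\R^2\setminus H_i$. Write $\rho_{I}$ for $\rho_\Omega$ with $\Omega=\bigcap_{i\in I}H_i$, and put
\[
\Theta_I=\sum_{I'\subset I}(-1)^{|I'|}\rho_{I^c\cup I'},\qquad\text{so that}\qquad\rho_{I'}=\sum_{I\cap I'=\emptyset}\Theta_I.
\]
Then $\Theta_I$ is the density of a family adapted to the sets $F_i\cap\mathcal C_I$, $i\in I$, where $\mathcal C_I=\bigcap_{j\notin I}\overline{H_j}$. Since $\mathcal C_I$ is convex, it suffices to consider curves in $\mathcal C_I$.

For $I\ne\emptyset$, call a maximal run of consecutive indices outside $I$ a \emph{gap}, and let $a(I)$ be the number of gaps. Comparing coefficients gives
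\begin{equation}\label{atoms}
\rho_P-\loc=\sum_{I\ne\emptyset}(a(I)-1)\Theta_I.
\end{equation}

If $I$ contains all indices, the family is confined, and its period exceeds $8A/L$. Indeed, let $\cK$ be the convex hull of a closed curve $\gamma$ meeting every $F_i$, and let $h_\cK$ be its support function. Then $2A\le\sum\ell_ih_\cK(n_i)$. Choose $p\ne p'$ bisecting the perimeter of $\cK$, and put the origin at their midpoint. Every $x\in\pa\cK$ satisfies $|x|\le\frac12(|x-p|+|x-p'|)\le|\gamma|/4$, and the first inequality is strict off the line $pp'$. So $h_\cK(n_i)\le|\gamma|/4$, with equality for at most two normals. Hence $2A<L|\gamma|/4$.

For a triangle this is the only term in \eqref{atoms}, which proves (1). For a quadrilateral the only other terms are $\Theta_{\{1,3\}}$ and $\Theta_{\{2,4\}}$. Each is the density of a wedge or strip cut along two opposite sides. So (2) follows from Proposition \ref{p:chords} and Lemma \ref{le:min}(2),(4).

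For (3), note that $\Theta^{s_i}$ is the sum of the $\Theta_I$ for which $\{i\}$ is a gap. Hence the coefficient of $\Theta_I$ in $\rho_P-\loc-\sum_{e\text{ minimal}}\Theta^e$ is
\[
c(I)=a(I)-1-\#\{i:s_i\text{ is minimal and }\{i\}\text{ is a gap}\}.
\]
By Lemma \ref{le:fps} and Proposition \ref{p:side}, it suffices to show that when $c(I)\ne0$ the family is confined with period greater than $2d$. The full index set has been treated. For any other such $I$, either the normal turns by less than $\pi$ across some gap, or $I$ consists of two parallel sides. In the latter case the curves meet both sides, whose distance exceeds $d$ by Lemma \ref{le:min}(1), since $P$ is not of band type.

In the former case, let $s_b,s_{b'}$ be the disjoint sides that border the gap. Extend them away from the gap to two rays. These rays diverge, and each curve in question meets both, so the family is confined. Contracting toward the intersection of the two lines shows that a shortest segment between the rays starts at the initial vertex $V$ of one of them. This segment begins in $\overline P$, and it reaches a side not containing $V$ no later than its other end. So the period is at least $2d$.

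Equality would force the curve to be a doubled minimal segment. By Lemma \ref{le:min}(1), $I$ would then be $\{i-1,i+1\}$ or $\{i-1,i,i+1\}$, with $s_i$ minimal. Opposite sides of a quadrilateral cannot both have angle sum greater than $\pi$. So $c(I)=0$ in both cases, a contradiction.

\emph{Darts.} Let $P=OXVY$ with reflex vertex $V$, and let $W_V,W_O$ be the wedges at $V,O$. Then $P=W_V\cap H_{OX}\cap H_{OY}$, $U_{XV}=W_V\cap H_{OX}$, and $U_{VY}=W_V\cap H_{OY}$. The intersections of $W_V,H_{OX},H_{OY}$ form a family adapted to their complements $F,F',F''$. Its density is
\[
-(\rho_P-\loc-\Theta^{XV}-\Theta^{VY}).
\]
Since $V$ is interior to the triangle $OXY$, the pointed convex cone $F-V$ contains $\overline{W_O}-O$. So $F,F',F''$ have no common direction, and the family is confined.

Let $\gamma$ meet all three sets. Translate it by a vector in $\overline{W_O}-O$ so that it lies in $\overline{W_O}$ and touches both boundary rays. It still meets $F$. Contract it toward $O$ until it first lies in $\overline P$. It now meets $OX$, $OY$, and $XV\cup VY$. It therefore meets two opposite sides, and it is not a doubled minimal segment. So the period exceeds $2d$, and (3) follows from Proposition \ref{p:side} and Lemma \ref{le:min}(3).
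\end{proof}

\section{Spectral uniqueness of a quadrilateral}\label{s:proof}

We say that two polygons \emph{share a side} if they have sides of equal length with the same pair of end angles, and either these angles add up to more than $\pi$, or they add up to $\pi$ and both polygons are trapezoids. The following two propositions reduce the theorems to a short case analysis.

\begin{prop}\label{p:hear}
For an admissible polygon, $\limsup_{k\to\infty}k^{-1}\log|\Xi_P|=-2d$. If two admissible polygons are isospectral and do not share a side, then neither is of band type, all their minimal sides are of altitude type, and they have the same values of
\[
\mathfrak m(\theta)=\sum_{e:\ \theta_e=\theta}\omega_e\quad(\text{for every }\theta),\qquad\Sigma=\sum_e\omega_eD_{\theta_e}\big(i(\tfrac\pi2-\beta_e)\big).
\]
The sums are over minimal sides.
\end{prop}

\begin{proof}
Suppose $P$ is not of band type. By Proposition \ref{p:exp} and Watson's lemma, $e^{2dk}\Xi_P$ has an asymptotic expansion in the powers $k^{-1/2-n}$, coming from \eqref{alt}, and $k^{-1-n}$, coming from \eqref{edge}, with $n\ge0$. The half-integer powers determine the Taylor series of the even analytic function $\Sigma+\eps\sum_\theta\mathfrak m(\theta)D_\theta(v)$, with sums over the sides of altitude type. By linear independence they determine $\mathfrak m$ and $\Sigma$, and they do not all vanish if there is such a side.

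We turn to the sides of edge type. Define $E_\theta(y)=D_\theta(u)$, where $e^y=\cosh u$. This function is meromorphic in the strip $|\operatorname{Im}y|<\pi/2$. It has just one pole there, a simple pole at $\log\sin\theta$, if $\theta<\pi$, and none if $\theta>\pi$. Put
\[
f(y,y')=\sum_e\big(E_{\theta_e}(y)+\eps E_{\theta_e}(y')\big)\big(E_{\beta_e}(y)+\eps E_{\beta_e}(y')\big),\qquad p(y)=\Big(\frac y{1-e^{-2y}}\Big)^{1/2},
\]
where the sum is over the minimal sides of edge type. These sides contribute $\frac1{2\pi^2}\int_0^\infty e^{-2kde^s}j(s)\,ds$, where
\[
j(s)=\int_0^1f\big(\sigma s,(1-\sigma)s\big)\,p(\sigma s)\,p\big((1-\sigma)s\big)\frac{d\sigma}{\sqrt{\sigma(1-\sigma)}}.
\]
The integer powers of $k$ determine the Taylor series of $j$ at $0$.

Suppose there is a minimal side of edge type. Let $\beta_0<\pi$ be the smallest angle on such a side, and $y_0=\log\sin\beta_0$. Then $j$ is holomorphic in the strip slit along $(-\infty,y_0]$. We compute its jump across the slit at $s=y_0+t$, for small $t<0$. By symmetry, $j$ is twice the integral over $[\frac12,1]$, and only the pole $\sigma=y_0/s$ crosses this interval. The jump is thus a nonzero constant times
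\[
\operatorname*{Res}_{y=y_0}f(y,s-y)\,\tilde p(y)\,\tilde p(s-y),\qquad\tilde p(y)=(e^{-2y}-1)^{-1/2}.
\]
This residue equals
\[
c\,\tilde p(t)\Big(\eps\sum_{e:\ \beta_e=\beta_0}n_eE_{\theta_e}(t)+c_1+\frac{c_2}{1-e^{2t}}\Big).
\]
Here $c\ne0$ depends only on $\beta_0$, and $n_e$ is $2$ if $\theta_e=\beta_0$ and $1$ otherwise. The last term comes from the double poles, through $\tilde p'/\tilde p=1/(1-e^{2t})$. The functions $1$, $1/(1-e^{2t})$, and $E_\theta$ are linearly independent, because the second is the only one singular at $t=0$. So the jump is nonzero. Hence $j$ determines $\beta_0$, and then the angles $\theta_e$ of the sides with $\beta_e=\beta_0$.

In every case the expansion of $e^{2dk}\Xi_P$ is nonzero. Together with Proposition \ref{p:exp}(2), this proves the formula for $d$. Since $e^{2dk}\Xi_P\to0$ exactly when $P$ is not of band type, the spectrum also detects band type. A minimal side of edge type has length $d$. So if one of two isospectral polygons, not of band type, has such a side, they share a side.

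Finally, consider two isospectral polygons of band type. They are trapezoids of the same height $d$. Let $\beta_1,\beta_2\le\pi/2$ be the smaller angles on the two legs. Then
\[
L-2A/d=d(\csc\beta_1+\csc\beta_2),\qquad q=\pi\big(g_0(\beta_1)+g_0(\beta_2)\big)-4/\pi.
\]
By Lemma \ref{le:g} the two trapezoids have the same $\beta_1,\beta_2$, so they share a leg.
\end{proof}

\begin{prop}\label{p:share}
Let $Q$ be a quadrilateral and $P$ an isospectral polygon that shares a side with it. If $P$ is a quadrilateral, or if both are convex, then they are congruent.
\end{prop}

\begin{proof}
Call the shared side $e$. Suppose first that both polygons are convex and $P$ has at least five sides. Extending the neighbors of $e$ until they meet adds congruent triangles to $P$ and $Q$. We obtain a convex polygon and a triangle with the same area and perimeter. By Lemma \ref{le:angles} the former has the larger $\Gamma$, which contradicts \eqref{lhu}.

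So $P$ is a quadrilateral. The two angles away from $e$ have known sum and known sum of reciprocals, so they are the same for $P$ and $Q$. Place the polygons so that $e$ and the rays extending its neighbors coincide. Let $f$ be the side of $Q$ opposite $e$.

If $Q$ is convex, let $W$ be the wedge or strip bounded by the lines of the neighbors of $e$, and put $\hat e=e$. If $Q=OXVY$ is a dart with $e=XV$, let the line $YV$ meet $OX$ at $Z$. Let $W$ be the wedge at $Z$ bounded by the rays $ZO$ and $ZY$, and put $\hat e=ZV$. In both cases $W$ and $\hat e$ are the same for $P$ and $Q$. Let $\sigma$ be the reflection in the axis of $W$. The angles and the area show that the fourth side of $P$ is $f$ or $\sigma f$. If it is $f$, then $P=Q$. If $\sigma\hat e=\hat e$, then $Q$ is convex and $P$ is $Q$ or $\sigma Q$. So assume that the fourth side is $\sigma f\ne f$ and that $\sigma\hat e\ne\hat e$.

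Let $\cT$ be the component of $W\setminus f$ whose closure contains $\hat e$. We apply Proposition \ref{p:chords} to the chords $\hat e$ and $f$, in $\Omega=W$ for convex $Q$ and in $\Omega=U_e$ for a dart. The densities are, respectively,
\[
\rho_W-\rho_{U_e}-\rho_\cT+\rho_Q\qquad\text{and}\qquad\rho_{U_e}-\rho_W-\rho_Q+\rho_\cT.
\]
For $P$ we replace $\cT$ by $\sigma\cT$ and $Q$ by $P$. We have $\int\rho_P=\int\rho_Q$, and $\rho_\cT-\rho_{\sigma\cT}$ is integrable and odd under $\sigma$. So the densities for $P$ and $Q$ have the same integral, and Proposition \ref{p:chords} gives
\begin{equation}\label{dist}
\dist(\hat e,f)=\dist(\hat e,\sigma f).
\end{equation}

We contradict \eqref{dist} by polarization (see \cite{bs}). Let $\cK_1$ be the closure of $W\setminus\cT$. Let $\cK_0$ be the closed part of $W$ cut off by $e$ if $Q$ is convex, and $\cK_0=\hat e$ for a dart. Then \eqref{dist} says that $\dist(\cK_0,\cK_1)=\dist(\cK_0,\sigma\cK_1)$, and these distances are attained only on the chords.

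Take the axis to be horizontal. For a point $x$, let $x^+$ be whichever of $x,\sigma x$ lies in the closed upper half-plane. After choosing which side is up, and exchanging $P$ and $Q$ if necessary, we may assume that $x\mapsto x^+$ maps each of $\cK_0,\cK_1$ into itself. Let $x\in\hat e$ and $y\in\sigma f$ realize the distance. Then $x^+\in\cK_0$, $y^+\in\cK_1$, and $|x^+-y^+|\le|x-y|$. By \eqref{dist} equality holds. So $x^+\in\hat e$, $y^+\in f$, and $x,y$ are not strictly on opposite sides of the axis.

The chords $f$ and $\sigma f$ meet only on the axis, as do $\hat e$ and $\sigma\hat e$. Hence $y$ is not above the axis and $x$ is not below it, so one of them lies on it. If $y$ does, then $x-y$ is perpendicular to both $f$ and $\sigma f$, which is impossible. Otherwise $x$ lies on the axis and $y$ does not. For convex $Q$, both $y-x$ and $\sigma y-x$ are then perpendicular to $e$, which forces $e$ to be horizontal; but $e$ crosses the axis. For a dart we get $x=Z$, whereas the point of $ZV$ nearest to $\sigma f$ is $V$. This completes the proof.
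\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{th:main} and \ref{th:convex}}]
Let $P$ be isospectral to $Q$, as in either theorem. By Proposition \ref{p:poly}, $P$ is a polygon. By Propositions \ref{p:exp}(1) and \ref{p:hear} and Lemma \ref{le:min}(4), a triangle is never isospectral to an admissible polygon. Two isospectral triangles are congruent by \cite{gm}.

We may therefore assume that $Q$ is a quadrilateral, and that either $P$ is a quadrilateral, or both are convex and $Q$ is not exceptional. By Proposition \ref{p:share} it suffices to show that they share a side. Suppose they do not. Then all their minimal sides are of altitude type, and they have the same $d$, $\mathfrak m$, and $\Sigma$. Note that a minimal side is determined by $d$, $\theta_e$, and $\beta_e$.

If some $\mathfrak m(\theta)$ is not an integer, both polygons have a minimal side with angles $\theta$ and $\pi/2$, a contradiction. So all these numbers are integers. If their sum is $1$, each polygon has either one minimal side with angles $\theta$ and $\beta<\pi/2$, or two with angles $\theta$ and $\beta=\pi/2$. By \eqref{Dg} and Lemma \ref{le:g}, $\Sigma$ determines $\beta$, again a contradiction.

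A quadrilateral has at most two sides with angle sum greater than $\pi$, and they are adjacent. So $Q$ has two adjacent minimal sides, with angles $\theta_i$ and $\beta_i<\pi/2$ for $i=1,2$. Likewise $P$ has two minimal sides with angles $\theta_i$ and $\beta_i'\le\pi/2$, where $\beta_i'=\pi/2$ stands for a pair of sides of weight $\frac12$, of which we choose one. We have
\begin{equation}\label{Sigma}
\sum_{i=1}^2D_{\theta_i}\big(i_0(\tfrac\pi2-\beta_i)\big)=\sum_{i=1}^2D_{\theta_i}\big(i_0(\tfrac\pi2-\beta_i')\big),\qquad i_0=\sqrt{-1}.
\end{equation}

\emph{Case 1: the minimal sides of $Q$ meet at their acute angle.} Then $\beta_1=\beta_2=\beta$, and both polygons are convex by Lemma \ref{le:min}(3). The fourth angle $\alpha$ of $Q$ satisfies $\alpha<\pi-\theta_i<\beta$ for $i=1,2$. Both terms in \eqref{Sigma} are strictly decreasing functions of the smaller angle, and $\beta_i'\ne\beta$. Hence $\beta_1'\ne\beta_2'$, so these angles occur at different vertices of $P$. Also $\beta_i'>\pi-\theta_i>\alpha$. The exterior angles of $P$ add up to $2\pi$, so any further angle of $P$ is at least $\pi-\theta_1$. Thus all angles of $P$ exceed $\alpha$.

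By Lemma \ref{le:angles}, the angles $\theta_1,\theta_2$ cannot occur at different vertices of $P$. So the two sides of $P$ meet at an angle $\theta=\theta_1=\theta_2$. Put $\alpha'=2\pi-\theta-\beta_1'-\beta_2'$. The function $1/(\pi-x)-1/\pi$ of the exterior angle $x$ is superadditive. Hence $q(P)$ is at most the value of $q$ for the four angles $\theta,\beta_1',\beta_2',\alpha'$. The numbers $\beta_1',\beta_2',\alpha'$ lie strictly between $\alpha$ and $\theta$, and have the same sum as $\alpha,\beta,\theta$. By majorization their reciprocals have a strictly smaller sum. So $q(P)<q(Q)$, a contradiction.

\emph{Case 2: the minimal sides of $Q$ meet at their larger angle $\theta$.} Write $Q=OXVY$, with this angle at $V$. Then $V$ is at distance $d$ from both lines $OX$ and $OY$. If $Q$ is convex, it is exceptional. So $P$ is a quadrilateral, and by Case 1, with the roles exchanged, its minimal sides also meet at the angle $\theta$. Cutting along $OV$ gives $2A=d(|OX|+|OY|)$. Hence
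\[
\csc\beta_1+\csc\beta_2=\frac Ld-\frac{2A}{d^2}=\csc\beta_1'+\csc\beta_2'.
\]
By \eqref{Sigma} and \eqref{Dg}, the sums of $g_\nu$ over the two pairs also agree, where $\nu=\pi/\theta\in(\frac12,2)$. Lemma \ref{le:g} shows that the pairs coincide. So $P$ and $Q$ share a side, which is the final contradiction.
\end{proof}

\begin{remark}
Theorem \ref{th:main} includes the exceptional quadrilaterals. We have not ruled out that one of them is isospectral to a convex polygon with five or more sides, and this is the only reason for excluding them from Theorem \ref{th:convex}. We also do not treat non-polygonal competitors for the Neumann condition.
\end{remark}

\begin{remark}
M\aa rdby and Rowlett \cite{mr} conjectured that the shortest closed geodesic of a convex polygon governs the exponential remainder in \eqref{heat}. Proposition \ref{p:hear} gives the exact decay rate of the Laplace transform $\Xi_P$ of this remainder for every convex polygon with at least four sides.
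\end{remark}

\end{document}
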